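\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A characterization of distorted diffeomorphisms\\ of simply connected manifolds of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-0.8cm}

\noindent{\bf Abstract:} Let $M$ be the $4$-sphere or a closed simply connected manifold of dimension at least $5$. We prove that a $C^\infty$ diffeomorphism of $M$ isotopic to the identity is $C^\infty$-distorted if and only if the derivatives of its positive and negative iterates grow subexponentially. In particular, unlike what happens on the interval, such a diffeomorphism is $C^\infty$-distorted as soon as it is $C^1$-distorted.

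\vspace{0.2cm}

\noindent{\bf Keywords:} Diffeomorphism group, distorted element, growth of derivatives, Lyapunov exponent.

\vspace{0.2cm}

\noindent{\bf 2020 Mathematics Subject Classification:} 20F65, 37C05, 37C85, 57S05.

\section*{Introduction}

An element $f$ of a group $G$ is {\em distorted}, in the sense of Gromov \cite{Gr}, if it lies in a finitely generated subgroup of $G$ whose word-length satisfies $\|f^n\|/n\to 0$. (We allow elements of finite order.) For diffeomorphisms of a closed manifold $M$ there is an obvious necessary condition. Since Lipschitz constants are submultiplicative, every distorted element of $\Diff^1(M)$ satisfies
\begin{equation}\label{sub}
\lim_{|n|\to\infty}\frac{\log\|Df^n\|_\infty}{|n|}=0.
\end{equation}
Equivalently, all Lyapunov exponents of all $f$-invariant probability measures vanish \cite{Sc}.

The basic problem of the subject is to decide which diffeomorphisms are distorted. Answering a question of Franks and Handel \cite{FH}, Calegari and Freedman \cite{CF} showed that rotations of the $2$-sphere are $C^\infty$-distorted. Avila \cite{Av} on the circle, and Militon \cite{Mi} in general, proved the same for diffeomorphisms whose iterates accumulate on the identity. A related question of Navas \cite{Na} asks whether, for $r<s$, a $C^s$ diffeomorphism can be $C^r$-distorted without being $C^s$-distorted. On the interval, he found examples that are $C^1$-distorted and $C^2$-undistorted, and Dinamarca and Escayola \cite{DE} improved $C^1$ to $C^{1+\alpha}$ for all $\alpha<1$. More recently, Eynard-Bontemps and Militon \cite{EM} characterized $C^\infty$ distortion for compactly supported diffeomorphisms of the line and for circle diffeomorphisms with a periodic point (see also \cite{EN}). To our knowledge, no characterization was available on any closed manifold of dimension greater than one. We give one here.

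\vspace{0.4cm}

\noindent{\bf Theorem.} {\em Let $M$ be the sphere $S^4$ or a closed simply connected manifold of dimension at least $5$. For every $f\in\Diff_0^\infty(M)$, the following are equivalent:

\vspace{0.1cm}

\noindent{\rm (i)} $f$ is distorted in $\Diff^\infty_0(M)$;

\noindent{\rm (ii)} $f$ is distorted in $\Diff^1(M)$;

\noindent{\rm (iii)} $f$ satisfies {\rm (\ref{sub})}.

\vspace{0.1cm}

\noindent The same holds on every closed connected manifold of dimension at least $4$ if $f$ is joined to the identity by an isotopy supported in a ball.}

\vspace{0.4cm}

Thus, for these diffeomorphisms, the answer to Navas' question is negative for $s=\infty$ and every $r\geq1$. Only the implication from (iii) to (i) needs a proof. As we recall in the Appendix, it fails on $S^1$, on $S^2$ and on tori. We do not know whether it holds on $S^3$ or on the other simply connected $4$-manifolds.

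The proof uses the dynamics only once. By (\ref{sub}), the map $f^n$ is the endpoint of an isotopy whose derivatives of each order are at most $e^{o(n)}$. We write the endpoint of any such isotopy as a product of boundedly many factors, each of which is either very close to the identity or a power of exponent $o(n)$ of a fixed diffeomorphism. The main case is that of the conjugates $hTh^{-1}$ of a single map $T$ that moves points along parallel lines. We cut $T$ into boundedly many pieces supported on thin tubes, so that only the restriction of $h$ to these tubes matters. In dimension at least $4$, any family of arcs can be straightened by boundedly many shears. Finally, large shears have short expressions, by the same affine relation that underlies the examples of \cite{Na,DE}.

Several ideas come from elsewhere. The passage to a finitely generated group is the method of \cite{CF,Av,Mi}. Cutting a displacement into strips and squeezing them appears in the work of Jerrard and Maor \cite{JM} on Sobolev metrics. Shears are a classical tool for straightening submanifolds and for producing jets in affine and complex geometry \cite{Ka,AL}. Our use of displaceable sets and handles follows Burago, Ivanov and Polterovich \cite{BIP} and Tsuboi \cite{Ts}, and the ordering of double points in \S3 is in the spirit of Zeeman's sunny collapsing \cite{Ze}.

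Below, all maps are of class $C^\infty$, and $\Diff_0^\infty$ denotes the group of diffeomorphisms joined to the identity by a compactly supported isotopy. The letter $d\geq4$ stands for the dimension.

\section{On sequences of subexponential complexity}

In this section, $M$ is a closed connected manifold or $\R^d$.

\vspace{0.3cm}

\noindent{\bf Tame objects.} From now on, numbers, sets and maps depend on an integer $n\to\infty$, which we omit from the notation. Those that do not depend on $n$ are called {\em fixed}, and assertions are only required to hold for large $n$. A subset of a Euclidean space is {\em bounded} if it lies in a fixed compact set. Diffeomorphisms and isotopies of $\R^d$ are assumed to have bounded support, except for the explicit coordinate changes of \S2.

A positive number is {\em tame} if it is at most $e^{o(n)}$. A {\em scale} is a number $2^{-m}$, where $m=o(n)$ is a nonnegative integer. By a diagonal argument, given countably many tame numbers, there is a scale whose product with each of them tends to $0$. This is what we mean by a {\em small scale}, the tame numbers being those attached to the objects already chosen. A {\em scale neighborhood} of a set is its $\rho$-neighborhood for some scale $\rho$.

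A map is {\em tame} if its $C^r$ norm is tame for every fixed $r$. For families of maps, the bounds are required to be uniform. For diffeomorphisms and local diffeomorphisms, we also require the norm of the inverse of the derivative to be tame. A {\em tame embedding} is an injective tame local diffeomorphism. A {\em tame isotopy} is a family $(h_t)_{t\in[0,1]}$ of tame diffeomorphisms, with $h_0=Id$, such that $(t,z)\mapsto h_t(z)$ is tame.

We will freely use the following facts. Tameness is preserved by composition and inversion, and the inverse function theorem applies to tame local diffeomorphisms on balls whose radius is a scale. For every set $Z\subset\R^k$ and every scale $\rho$, convolution gives a tame function with values in $[0,1]$ that equals $1$ on $Z$ and vanishes outside its open $\rho$-neighborhood. If $\sigma$ is a fixed diffeomorphism and $m=o(n)$, then $\sigma^m$ is tame. Finally, consider a tame vector field, possibly with parameters, whose first derivative in the phase variables is $o(n)$. Gronwall's inequality for the successive variational equations shows that its flow is a tame isotopy.

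\begin{lem}\label{iterates}
If $f\in\Diff_0^\infty(M)$ is fixed and satisfies {\rm (\ref{sub})}, then $f^n$ is the endpoint of a tame isotopy. If $f$ is isotopic to the identity inside a ball, this isotopy can be taken with support in that ball.
\end{lem}

\begin{proof}
Fix $\eps>0$, a Riemannian metric $g$, and $N$ such that $\|Df^N\|_\infty\leq e^{\eps N}$. For the metric $\sum_{i=0}^{N-1}e^{-2\eps i}(f^i)^*g$ we have $\|Df\|_\infty\leq e^\eps$. Let $a_r(n)$ be the supremum norm of the $r$-th covariant derivative of $f^n$ for this metric. The chain rule for $f\circ f^n$ gives
$$a_r(n+1)\leq e^\eps a_r(n)+C_r\sum a_{r_1}(n)\cdots a_{r_j}(n),$$
where the sum runs over $j\geq2$ and $r_1+\dots+r_j=r$. By induction, $a_r(n)=O(e^{r\eps n})$. Since $\eps$ is arbitrary and (\ref{sub}) also controls the inverses, the family $(f^i)_{0\leq i\leq n}$ is tame. Now fix an isotopy $(f_t)$ from $Id$ to $f$ that is constant near its ends, and let $h_t:=f_{nt-i}f^i$ for $i\leq nt\leq i+1$.
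\end{proof}

\noindent{\bf Short diffeomorphisms.} A diffeomorphism is {\em $C^r$-null} if it tends to $Id$ in the $C^r$ topology as $n\to\infty$. It is {\em elementary} if it is a product of a fixed number of factors, each of which is either $C^\infty$-null or of the form $\sigma^m$, with $\sigma\in\Diff_0^\infty(M)$ fixed and $|m|=o(n)$. Elementary diffeomorphisms are tame.

A diffeomorphism is {\em short} if there is a fixed $p$ such that, for every fixed $r\geq1$, it can be written as
$$w_0\,e_1\,w_1\cdots e_p\,w_p,$$
with the $w_i$ elementary and the $e_i$ $C^r$-null. The factors may depend on $r$, but $p$ may not. Both the elementary and the short diffeomorphisms form groups. Both notions are preserved when we transport diffeomorphisms of $\R^d$ to a manifold by a fixed {\em chart}, by which we always mean an open set identified with $\R^d$.

We will use three known results.

\vspace{0.15cm}

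\noindent (T) (Thurston \cite{Th}) The group $\Diff_0^\infty(M)$ is simple. In particular, it is generated by time-one maps of vector fields.

\vspace{0.15cm}

\noindent (P) (Local perfectness, see \cite[Appendix]{Mi} and \cite{HRT}) Let $K$ be a compact subset of an open set $U\subset M$. There is an integer $c$ such that, for every neighborhood $\mathcal V$ of $Id$ in the $C^\infty$ topology, every diffeomorphism supported in $K$ and close enough to $Id$ is a product of $c$ commutators of elements of $\mathcal V$ supported in $U$.

\vspace{0.15cm}

\noindent (M) (Militon \cite[Lemme 1]{Mi}) If $M$ is closed, there are neighborhoods $\mathcal U_j$ of $Id$ in $\Diff^\infty_0(M)$ and numbers $K_j$, $j\geq 1$, with the following property. For every choice of elements $g_j\in\mathcal U_j$, there is a finite subset of $\Diff_0^\infty(M)$ with respect to which each $g_j$ has word-length at most $K_j$.

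\begin{lem}\label{criterion}
Let $M$ be closed and let $f\in\Diff_0^\infty(M)$ be fixed. If $f^n$ is short, then $f$ is distorted in $\Diff_0^\infty(M)$.
\end{lem}

\begin{proof}
We choose the $g_j$ of (M) in finite blocks. Suppose that $g_1,\dots,g_J$ form the first $q-1$ blocks. Choose $r$ such that each of $\mathcal U_{J+1},\dots,\mathcal U_{J+p}$ contains a $C^r$ neighborhood of $Id$, and take the corresponding expression for $f^n$. Reserve the indices $J+1,\dots,J+p$ for the $e_i$, and the next ones for the finitely many $C^\infty$-null factors of the $w_i$. By (T), each fixed $\sigma$ that occurs in the $w_i$ is a product of time-one maps. Give each of these maps a further index $j$, and let $g_j\in\mathcal U_j$ be a root of it.

For large $n$, all null factors lie in the neighborhoods reserved for them. If we use them as the corresponding $g_j$, then (M) will bound the word-length of $f^n$ by a constant plus a constant times the sum of the exponents $|m|$. The constants depend neither on $n$ nor on later blocks, so this bound is $o(n)$. We complete the $q$-th block using a value $n_q$ for which the bound is at most $n_q/q$.

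Add $f$ to the finite set given by (M). Then $\|f^{n_q}\|/n_q\to0$, and subadditivity yields $\|f^n\|/n\to0$.
\end{proof}

\section{Distortion for diffeomorphisms supported in a ball}

By Lemmas \ref{iterates} and \ref{criterion}, the last assertion of the Theorem follows from the next proposition.

\begin{prop}\label{ball}
For $d\geq4$, the endpoint of every tame isotopy of $\R^d$ is short.
\end{prop}

We write points as $z=(z_1,\dots,z_d)$, or as $(x,y)$ with $x\in\R$ and $y=(y_2,\dots,y_d)$, and we use the maximum norm. A map defined on a subset of $\R^d$ is {\em realizable} if it is the restriction of an elementary diffeomorphism. Compositions and inverses of realizable maps are realizable.

\vspace{0.3cm}

\noindent{\bf Shears and dilations.} A {\em shear} adds to one coordinate a tame function of the other ones. A {\em dilation} multiplies one coordinate by a scale or by its inverse.

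Fix $R>0$. Take a diffeomorphism from $]-R-1,R+1[$ onto $\R$ that is the identity on $[-R,R]$ and equals $\pm\exp(\exp(1/s))$ at small distance $s$ from the endpoints. As in \cite{Na,DE}, it conjugates the flows $x\mapsto x+t$ and $x\mapsto2^{-t}x$ to flows $\tau^t$ and $\hat\tau^t$ that extend smoothly by the identity outside $J:=[-R-1,R+1]$. They satisfy $\hat\tau^1\tau^t\hat\tau^{-1}=\tau^{t/2}$. For a tame function $\varphi$ on $\R^{d-1}$ with bounded support, let
$$S_\varphi(x,y):=(\tau^{\varphi(y)}(x),y).$$
This map is supported in $J\times\supp(\varphi)$, and $S_{\varphi+\psi}=S_\varphi S_\psi$.

\begin{lem}\label{shears}
The map $S_\varphi$ is elementary. Shears, dilations and rotations are realizable on every bounded set whose image is bounded.
\end{lem}

\begin{proof}
Let $\sigma(x,y):=(\hat\tau^{\chi(y)}(x),y)$, where $\chi$ is a fixed compactly supported function that equals $1$ on a large cube. Then $\sigma^mS_\varphi\sigma^{-m}=S_{2^{-m}\varphi}$, which is $C^\infty$-null if $2^{-m}$ is a small scale. For $R$ large, the maps $S_\varphi$ and $\sigma^{\pm m}$ realize the shears and dilations of the first coordinate, and the other coordinates are treated alike. Finally, a rotation is a product of a fixed number of linear shears with bounded coefficients.
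\end{proof}

We also need dilations with variable ratio, with control of the support.

\begin{lem}\label{over}
There is a universal power of two $C\geq2$ with the following property. Let $\varphi$ be a tame function on $\R$ with bounded support and $\|\varphi\|_\infty=o(n)$, and let $2\leq a\leq d$. Then some elementary diffeomorphism supported in $\supp(\varphi)\times[-C,C]^{d-1}$ coincides with $y_a\mapsto2^{\varphi(x)}y_a$ at all points where $|y|\leq1$ and $|2^{\varphi(x)}y_a|\leq1$.
\end{lem}

\begin{proof}
Choose $b\neq a$ in $\{2,\dots,d\}$ and a positive integer $m=o(n)$ with $m\geq\|\varphi\|_\infty$. Let $\sigma$ and $\delta$ be fixed elements of $\Diff_0^\infty(\R^d)$ that preserve $x$ and are given by $y_a\mapsto2^{y_b}y_a$ and $y_a\mapsto y_a/2$, respectively, when $x\in\supp(\varphi)$ and $|y|\leq2$. By Lemma \ref{shears}, there is an elementary $S$ that preserves $x$, is the identity for $x\notin\supp(\varphi)$, and is given by $y_b\mapsto y_b+\varphi(x)/m$ for $|y|\leq2$. All three maps can be taken with support in $\{|y|\leq C\}$, for a universal $C$. Consider
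$$\delta^{-m}S^{-1}\sigma^mS\,\sigma^{-m}\delta^m.$$
This is the identity for $x\notin\supp(\varphi)$. The points of the statement remain in $\{|y|\leq2\}$ along the composition, and their coordinate $y_a$ gets multiplied by $2^{-my_b}2^{m(y_b+\varphi(x)/m)}=2^{\varphi(x)}$.
\end{proof}

\noindent{\bf Realizing maps near arcs.} The next two lemmas are the reason for the hypothesis $d\geq4$.

\begin{lem}\label{matrices}
Let $I'\subset\R$ be a bounded disjoint union of compact intervals whose lengths are bounded below by a scale. Let $A:I'\to\mathrm{GL}^+(d-1,\R)$ be tame, with tame pointwise inverse. Then $A$ is a pointwise product of a fixed number of maps of the same kind, each taking values either in the positive diagonal matrices or in a one-parameter group of elementary matrices.
\end{lem}

\begin{proof}
Gaussian elimination proves the claim for maps into triangular matrices with positive diagonal, and for maps into a small fixed neighborhood of the identity. By the Gram--Schmidt process, it remains to treat maps into $\mathrm{SO}(d-1)$. Lift such a map to a map $O$ into $\mathrm{Spin}(d-1)$, a group that is compact and, since $d\geq4$, simply connected. It suffices to write $O$ as a product of a fixed number of tame maps with values near the identity.

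Fix a bi-invariant metric, a small $\delta>0$ and a finite $\delta$-dense set. For each point $s$ of this set, fix a path from the identity to $s$. For each pair $s,s'$ at distance at most $3\delta$, fix a path of length at most $3\delta$ from $s$ to $s'$, constant near its ends. Fix also a smooth homotopy from the constant path at the identity to this path, which near the two ends follows the paths chosen for $s$ and $s'$.

Divide $I'$ into intervals of length comparable to a small scale, and approximate $O$ at the division points by points of the finite set. Concatenating the corresponding homotopies, we get a tame family $O_u:I'\to\mathrm{Spin}(d-1)$, $u\in[0,1]$. The map $O_0$ is constantly the identity, $O_1$ is $5\delta$-close to $O$, and $\partial O_u/\partial u$ is bounded by a fixed constant. For a large fixed $N$, the maps $OO_1^{-1}$ and $O_{(i+1)/N}O_{i/N}^{-1}$ are the desired factors.
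\end{proof}

\begin{lem}\label{arcs}
Let $I\subset[0,1]$ be compact, and let $u$ be an orientation-preserving tame embedding of a scale neighborhood of $I\times\{0\}$ onto a bounded subset of $\R^d$. Then $u$ is realizable on some scale neighborhood of $I\times\{0\}$.
\end{lem}

\begin{proof}
We are free to compose $u$ on the left with elementary diffeomorphisms. Below, $I'$ is a closed scale neighborhood of $I$ in $\R$, which we shrink a fixed number of times in order to cut off functions.

Let $\gamma(t):=u(t,0)$. Since $u$ is a tame embedding, the norm of $(\gamma(s)-\gamma(t))/(s-t)$ is bounded below by a scale on $I'\times I'$. This quotient is a tame function of $(s,t)$, because $\gamma$ extends from $I'$ to a tame map on $\R$. Hence there is a tame $L$ such that, for every $\delta<1$, the secant and tangent directions of $\gamma$ are covered by $L\delta^{-2}$ balls of radius $\delta$ in $S^{d-1}$. As $d-1\geq3$, comparing volumes shows that, for a small scale $\delta$, some direction is $\delta$-far from all of them. After a rotation, we may assume that it is the direction of the $x$-axis.

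Write $\gamma=(\gamma_1,\bar\gamma)$. Now $|\bar\gamma(s)-\bar\gamma(t)|/|s-t|$ is bounded below by a scale, so $\bar\gamma$ has an embedded normal tube in $\R^{d-1}$ whose radius is a scale. Using the projection of this tube and a cut-off, we find a tame function $\varphi$ on $\R^{d-1}$ with $\varphi(\bar\gamma(t))=t-\gamma_1(t)$ for $t\in I'$. Compose $u$ with the shear $x\mapsto x+\varphi(y)$, and then with the $d-1$ shears $y\mapsto y-\bar\gamma(x)$. We are reduced to the case where $u(x,0)=(x,0)$ for $x\in I'$.

Let $A(x)$ be the derivative at $(x,0)$ of the $y$-component of $u$ with respect to $y$. By Lemmas \ref{shears}, \ref{over} and \ref{matrices}, the map $(x,y)\mapsto(x,A(x)^{-1}y)$ is realizable on a scale neighborhood of $I\times\{0\}$. So we may also assume that $A(x)$ is the identity.

Finally, let $\Delta(x,y):=(x,\lambda y)$ for a scale $\lambda$. By Taylor's formula, the $C^r$ norm of $\Delta^{-1}u\Delta-Id$ on $I'\times[-2,2]^{d-1}$ is at most $\lambda$ times a tame number independent of $\lambda$. Multiply this difference by a tame cut-off function, and take $\lambda$ small. We get a $C^\infty$-null diffeomorphism $e$ such that $u=\Delta e\Delta^{-1}$ on a scale neighborhood of $I\times\{0\}$.
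\end{proof}

Applying this twice with $I=\{1/N,2/N,\dots,1\}$, we obtain the following. Let $(p_i)$ and $(q_i)$ be bounded families of $N$ points, the mutual distances in each family being at least a scale. Let $(A_i)$ be a tame family in $\mathrm{GL}^+(d,\R)$ with tame inverses. Then
\begin{equation}\label{points}
z\mapsto q_i+A_i(z-p_i)\quad(z\mbox{ near }p_i)
\end{equation}
is realizable on a scale neighborhood of $\{p_1,\dots,p_N\}$.

\vspace{0.3cm}

\noindent{\bf Realizing maps on cubes.} The neighborhoods obtained so far are extremely thin. We now deal with sets so large that a fixed number of them covers a whole cube. A {\em grid} of radius $\rho$, where $\rho$ is a scale, is a family of distinct cubes $q_i+[-\rho,\rho]^d$ with bounded union such that corresponding coordinates of any two centers either coincide or differ by at least $4\rho$.

\begin{lem}\label{grids}
Given a bijection between the cubes of two grids, the map that sends each cube onto the corresponding one by a translation and a positive homothety is realizable.
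\end{lem}

\begin{proof}
By (\ref{points}), it suffices to realize the contraction of all cubes of a grid about their centers by an arbitrary scale $\lambda$. We do this one coordinate at a time, say for $z_1$. Let $a_j$ be the distinct first coordinates of the centers, and let $\varphi$ be a tame function equal to $a_j$ on each $[a_j-\rho,a_j+\rho]$. Dilate $z_2$ so that $|z_2|\leq\rho$ on all the cubes. Then apply, in this order,
$$z_2\mapsto z_2+\varphi(z_1),\qquad z_1\mapsto z_1-\varphi(z_2),\qquad z_1\mapsto\lambda z_1,$$
$$z_1\mapsto z_1+\varphi(z_2),\qquad z_2\mapsto z_2-\varphi(z_1),$$
and undo the dilation of $z_2$. For a point with $|z_1-a_j|\leq\rho$, each occurrence of $\varphi$ takes the value $a_j$. The total effect is $z_1\mapsto a_j+\lambda(z_1-a_j)$.
\end{proof}

\begin{lem}\label{thick}
Let $h$ be a tame diffeomorphism of $\R^d$ and $B$ a fixed cube. There are a scale $\delta$ and sets $E_j$, $1\leq j\leq16^d$, such that:

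\noindent{\rm (a)} every subset of $B$ of diameter at most $\delta$ lies in some $E_j$;

\noindent{\rm (b)} for every $j$ and every fixed $r\geq1$, the map $h$ coincides on $E_j$ with a product $wew'$, where $w,w'$ are elementary and $e$ is $C^r$-null.
\end{lem}

\begin{proof}
Choose a scale $\kappa\to0$ so small that the maps
$$z\mapsto\kappa^{-1}Dh(q)^{-1}\big(h(q+\kappa z)-h(q)\big)$$
tend to the identity in $C^\infty$ on $[-1,1]^d$, uniformly in $q$. Consider a grid of cubes $Q_1,\dots,Q_N$ of radius $\kappa^2$, with centers $q_i$, and let $g_i$ be the above map for $q=q_i$. Put
$$\mu:=\kappa^{2d},\qquad\iota_i(z):=4\mu i\,(1,\dots,1)+\mu z.$$
Since $N=O(1/\mu)$, the cubes $\iota_i([-1,1]^d)$ form a grid. Their projections to each axis are disjoint.

Say that a family $(v_i)$ of maps between subsets of $[-1,1]^d$ is {\em realizable in parallel} if the union of the maps $\iota_iv_i\iota_i^{-1}$ is realizable. This happens in three cases.

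\vspace{0.1cm}

\noindent -- The $v_i$ form a tame family of shears of the same coordinate. Their union is then the restriction of a single shear.

\vspace{0.1cm}

\noindent -- All $v_i$ equal $z_a\mapsto\theta(z_a)$, for a fixed increasing diffeomorphism $\theta$ between compact intervals. Indeed, a shear brings the $a$-th coordinate of all centers to $0$. We then dilate $z_a$ by $1/\mu$, apply a fixed diffeomorphism, and undo the first two steps.

\vspace{0.1cm}

\noindent -- The $v_i$ are linear, orientation preserving, and tame with tame inverses. Indeed, we may contract the cubes by Lemma \ref{grids}, apply (\ref{points}), and expand them back.

\vspace{0.1cm}

Now fix $r$, and let $\ell:=(2d+1)r$. Consider the finitely many vector fields
$$z^\alpha Z(z_a)\,\frac{\partial}{\partial z_a},\qquad\alpha_a=0,\quad|\alpha|\leq\ell,\quad Z(s)\in\{1,1+s,\dots,1+s^\ell\}.$$
Their $\ell$-jets at $0$ span all $\ell$-jets of vector fields. On $[-1/2,1/2]^d$, the change of variable $z_a\mapsto\int_0^{z_a}ds/Z(s)$ turns the flow of such a field into a flow of shears. Let $P_t$ be the composition of all these flows in a fixed order, $t$ being the vector of their times. By the first two cases above, $(P_{t_i})$ is realizable in parallel on $[-1/4,1/4]^d$ whenever the $t_i$ are small enough. Moreover, the $\ell$-jet of $P_t$ at $0$ is a submersive function of $t$ at $t=0$. Hence there are $t_i$, tending uniformly to $0$, such that $P_{t_i}$ and $g_i$ have the same $\ell$-jet at $0$.

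Let $\zeta$ be a fixed function that equals $1$ on $[-1,1]^d$ and is supported in $[-2,2]^d$. The maps
$$v_i(z):=z+\zeta(z/\kappa)\big(P_{t_i}^{-1}g_i(z)-z\big)$$
are at $C^r$ distance $O(\kappa^{\ell+1-r})$ from the identity. Thus the union $e$ of the maps $\iota_iv_i\iota_i^{-1}$, extended by the identity, is at $C^r$ distance $O(\kappa^{\ell+1-r}\mu^{-r})=O(\kappa)$ from the identity. So $e$ is $C^r$-null.

Let $\nu\leq 1$ be a fixed power of two such that all sets $\nu h(Q_i)$ lie in $[-1/2,1/2]^d$. By Lemma \ref{grids}, some elementary $w'$ sends $q_i+\kappa z$ to $\iota_i(z)$ for $|z|\leq\kappa$. Apply $w'$, then $e$, and then, in parallel, the maps $P_{t_i}$, the linear maps $\nu\kappa Dh(q_i)$ and the translations by $\nu h(q_i)$. On each $Q_i$, the result is the map $z\mapsto\iota_i(\nu h(z))$.

Take a second grid, and keep only those cubes $Q'$ that lie in some $h(Q_i)$. The corresponding cubes $\iota_i(\nu Q')$ form a grid, and Lemma \ref{grids} sends them back onto the $Q'$. Therefore (b) holds for the union $E$ of the sets $h^{-1}(Q')$. Notice that $E$ depends on the two grids but not on $r$.

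To conclude, take the cubes of radius $\kappa^2$ centered on $\kappa^2\Z^d$ that meet $B$. For a small scale $\rho$, take also the cubes of radius $\rho$ centered on $\rho\Z^d$ that meet $h(B)$. Each of these two families splits into $4^d$ grids, which gives $16^d$ sets $E$. If $\delta$ is a small scale, the image of a subset of $B$ of diameter at most $\delta$ lies in a cube of the second family. The preimage of this cube lies in a cube of the first family. This proves (a).
\end{proof}

\noindent{\bf Conjugates of a single diffeomorphism.} We fix once and for all a nontrivial map $T:=S_\chi$, with $\chi$ a fixed compactly supported function. The following is the central step.

\begin{lem}\label{conj}
For every tame diffeomorphism $h$ of $\R^d$, the conjugate $hTh^{-1}$ is short.
\end{lem}

\begin{proof}
Let $H$ be the group of elementary diffeomorphisms $g$ for which $hgh^{-1}$ is short. The conjugate $hgh^{-1}$ depends only on $g$ and on the restriction of $h$ to $\supp(g)$. Hence $H$ contains every elementary $g$ supported in a set on which $h$ is realizable. It also contains those supported in one of the sets $E_j$ of Lemma \ref{thick}, which we apply to a large cube $B$. We must show that $T\in H$.

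Let $\eps$ be a small scale, with $2C\eps\leq\delta$. Take a tame partition of unity on $\R^{d-1}$ subordinate to the cubes of radius $\eps$ centered on $\eps\Z^{d-1}$, and group its terms according to the class of the center modulo $4C\eps\Z^{d-1}$. This writes $T$ as a product of $(4C)^{d-1}$ maps $S_\varphi$. Each is supported in a bounded union of {\em tubes}
$$J\times\big(y^i+[-\eps,\eps]^{d-1}\big),$$
with all $y^i$ in the same class. It suffices to treat one of these maps.

Let $u$ be an orientation-preserving tame embedding, affine on each component of its domain, that sends disjoint subintervals of $[0,1]\times\{0\}$ onto the cores $J\times\{y^i\}$. Lemma \ref{arcs} for $u$ and for $hu$ shows that $h$ is realizable on a scale neighborhood $V$ of the cores. We will find $\Theta\in H$ that maps all tubes into $V$. Then $\Theta S_\varphi\Theta^{-1}\in H$, hence $S_\varphi\in H$.

Consider the cubes of radius $C\eps$ centered at the points $(l\eps,y^i)$, where $l\in\Z$ and $l\eps$ is within $\eps$ of $J$. Each meets only its own tube. They split into a fixed number of grids, each contained in a single $E_j$. Fix a function $\zeta:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and let $2^{-m}$ be a scale. We claim that each grid supports an elementary diffeomorphism that is given by
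$$(x,y)\mapsto\big(x,\ y^i+2^{-m\zeta(x/\eps-l)}(y-y^i)\big)$$
on the part $|y-y^i|\leq\eps$ of its cube centered at $(l\eps,y^i)$. By Lemma \ref{grids}, it is enough to build the rescaled copy of this map on a grid with the same number of cubes, of some radius $C\eps'$, centered on the $x$-axis. For this, apply Lemma \ref{over} for $a=2,\dots,d$, and conjugate by a realization of $(x,y)\mapsto(x,\eps'y)$.

These diffeomorphisms lie in $H$; let $\Theta$ be their product. On each tube, all factors preserve $x$ and do not increase the distance to the core. For each $x\in J$, at least one of them multiplies this distance by $2^{-m}$. Thus $\Theta$ maps the tubes into $V$ if $2^{-m}$ is small.
\end{proof}

\noindent{\bf A telescoping argument.} In the next lemma, $M$ is $\R^d$ or a closed connected manifold. In the second case, we view $T$ in a fixed chart. We say that a fixed compact set $W\subset M$ is {\em compressible} if there are fixed $\sigma_0,\sigma_1,\sigma_2\in\Diff_0^\infty(M)$ that map $W$ onto pairwise disjoint subsets of $W$.

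\begin{lem}\label{swindle}
Let $(h_t)$ be a tame isotopy supported in a fixed compact subset of the interior of a compressible set $W$. Then $h_1$ is a product of a fixed number of conjugates of $T^{\pm1}$ by tame diffeomorphisms.
\end{lem}

\begin{proof}
We write $\equiv$ for equality in the quotient of the group of tame diffeomorphisms by the normal closure of $T$. By (T), every fixed element of $\Diff_0^\infty(M)$ is trivial in this quotient. If $a,b$ are tame and supported in $W$, then
\begin{equation}\label{comm}
[a,b]\equiv[\sigma_0a\sigma_0^{-1},\sigma_1b\sigma_1^{-1}]=Id.
\end{equation}

A word $v=v_1\cdots v_l$ in the letters $0,1$ encodes a dyadic interval $[s,t]\subset[0,1]$. Let
$$g_v:=h_s^{-1}h_t,\qquad\Phi_v:=\sigma_{v_l}\cdots\sigma_{v_1}\sigma_2.$$
Then $g_v=g_{v0}g_{v1}$. The sets $\Phi_v(W)$, for all words of all lengths, are pairwise disjoint. Choose $m=o(n)$ such that the $g_v$ with $|v|=m$ tend uniformly to $Id$ in $C^\infty$. For $0\leq l\leq m$ and $j\in\{0,1\}$, set
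$$X_l:=\prod_{|v|=l}\Phi_vg_v\Phi_v^{-1},\qquad A_j:=\prod_{|v|<m}\Phi_vg_{vj}\Phi_v^{-1}.$$
These maps, as well as $Y:=X_1\cdots X_{m-1}$, are tame, since their factors are uniformly tame and have disjoint supports. We have
$$X_0Y=A_0A_1\equiv(\sigma_0A_0\sigma_0^{-1})(\sigma_1A_1\sigma_1^{-1})=X_mY.$$
Hence $h_1\equiv X_0\equiv X_m$. By (P), each $g_v$ with $|v|=m$ is a product of $c$ commutators of maps that are supported in $W$ and tend uniformly to $Id$. So $X_m$ is a product of $c$ commutators of tame diffeomorphisms supported in $W$, and (\ref{comm}) gives $X_m\equiv Id$.
\end{proof}

Every closed ball of $\R^d$ is compressible. Proposition \ref{ball} thus follows from Lemmas \ref{conj} and \ref{swindle}.

\section{Distortion on simply connected manifolds}

Now let $M$ be $S^4$ or a closed simply connected manifold of dimension $d\geq5$. By Lemmas \ref{iterates} and \ref{criterion}, the next proposition completes the proof of the Theorem.

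\begin{prop}\label{general}
The endpoint of every tame isotopy of $M$ is short.
\end{prop}

We already know this for isotopies {\em supported in a ball}, that is, in a fixed compact subset of a fixed chart. The usual fragmentation lemma does not suffice to conclude, because its number of factors grows with $n$. Nor can we cut off the vector field that generates the isotopy, because the resulting flow need not be tame. Instead, we will shrink the support one handle at a time.

\vspace{0.3cm}

\noindent{\bf The handles.} Fix a Morse function on $M$ whose critical values are distinct and ordered according to the index. On $S^4$, take the height function. Fix a descending gradient-like flow, and let $\Sigma_i$ be the stable manifold of the $i$-th critical point, counted from below. The set $U_i:=\Sigma_1\cup\dots\cup\Sigma_i$ is open, and $\Sigma_i$ is a closed submanifold of it. If the index is $j$, then $\Sigma_i$ has a tubular neighborhood in $U_i$ with coordinates
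$$(x,y)\in\R^k\times\R^j,\qquad k:=d-j,\qquad\Sigma_i=\{y=0\}.$$
In these coordinates we use Euclidean norms.

Every compact subset of $U_i$ lies in the interior of the image $W\subset U_i$ of a sublevel set under a map of the flow. The flow pushes $W$ into any neighborhood of the compact union $Y$ of the first $i$ unstable manifolds. General position then gives two standard facts.

\vspace{0.15cm}

\noindent (A) If $j\leq1$, every compact subset of $U_i$ lies in a chart. Indeed, $W$ is a regular neighborhood of a graph. Since $M$ is simply connected and $d\geq4$, this graph can be moved into a chart by an ambient isotopy.

\vspace{0.15cm}

\noindent (B) If $j\leq2$, then $W$ is compressible. Indeed, $Y$ is a finite union of submanifolds of dimension less than $d/2$ (on $S^4$ it is a point). So three diffeomorphisms close to $Id$ send $Y$, and hence a neighborhood of $Y$, to disjoint subsets of $W$.

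\begin{lem}\label{push}
Suppose that $j\geq1$. Let $K\subset U_i$ be a fixed compact set and $\rho$ a scale. Some elementary diffeomorphism sends all points of $K$ at distance at least $\rho$ from $\Sigma_i$ into a fixed compact subset of $U_{i-1}$.
\end{lem}

\begin{proof}
Fix a set $V=\{|x|<R,\,|y|<1\}$ that contains $K\cap\Sigma_i$. Multiply the radial field $y\,\partial/\partial y$ by a fixed nonnegative function with compact support in the chart that equals $1$ on $V$. Along its flow, $|y|$ does not decrease. Hence the forward orbit of the compact set $(K\setminus V)\cup\{|x|\leq R,\,|y|=1\}$ is relatively compact in $U_{i-1}$. The points under consideration enter this set in time $O(1+\log(1/\rho))=o(n)$, so a power of the time-one map works.
\end{proof}

\noindent{\bf Isotopies along lines.} We first extend Lemma \ref{conj} to $M$.

\begin{lem}\label{curves}
Let $\Gamma\subset M$ be the union of a tame number of curves of tame length. Some elementary diffeomorphism sends a scale neighborhood of $\Gamma$ into a fixed compact subset of a fixed chart.
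\end{lem}

\begin{proof}
Suppose that $\Gamma$ lies in a fixed compact set $K\subset U_i$, with $j\geq2$. There is a tame $L$ such that, for all $\delta<1$, the set $\Gamma$ is covered by $L/\delta$ balls of radius $\delta$. Take the part of $\Gamma$ that lies in a fixed compact neighborhood of $K\cap\Sigma_i$, and project it to $\R^j$. The $\delta$-neighborhood of this projection has volume $O(L\delta^{j-1})$. For a small scale $\delta$, it therefore misses some vector $v$ with $|v|\leq1/n$.

The translation $y\mapsto y-v$, cut off by a fixed function equal to $1$ on that compact neighborhood, is $C^\infty$-null. It moves $\Gamma$ off a scale neighborhood of $\Sigma_i$. Lemma \ref{push} then moves $\Gamma$ into a fixed compact subset of $U_{i-1}$, and the lengths remain tame. Starting from $U_i=M$, we repeat this until (A) applies. The resulting diffeomorphism is tame, so it sends a scale neighborhood of $\Gamma$ into a slightly larger compact subset of the chart.
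\end{proof}

\begin{lem}\label{lines}
Let $J$ be a fixed compact interval and $\Omega\subset\R^{d-1}$ a closed bounded set. Let $(g_t)$ be a tame isotopy of $\R^d$ that is supported in $J\times\Omega$ and preserves every line $\R\times\{y\}$. Let $u$ be a tame embedding of a scale neighborhood of $J\times\Omega$ into $M$. Then $ug_1u^{-1}$, extended by the identity, is short.
\end{lem}

\begin{proof}
For a small scale $\eps$, let $\chi_1,\dots,\chi_N$ be the grouped partition of unity from the proof of Lemma \ref{conj}. Recall that $N$ is fixed. Put $s_l:=\chi_1+\dots+\chi_l$ and $g^l_t(x,y):=g_{ts_l(y)}(x,y)$. These are tame isotopies, since they preserve the lines and have triangular derivatives. The isotopy $(g_t)$ is the product of the isotopies $(g^{l-1}_t)^{-1}g^l_t$. So we may assume that $(g_t)$ is supported in one family of tubes as in that proof, all of which meet $J\times\Omega$.

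Cover these tubes by the same cubes as before, split into a fixed number of grids. Fix a function $\zeta\geq0$ that equals $1$ on $[-1,1]^d$ and is supported in $[-2,2]^d$. On each cube, place a copy, rescaled by $\eps$, of the flow of $-\zeta(x,y)\,y\,\partial/\partial y$ up to a time $m=o(n)$. This gives one tame isotopy for each grid. The product $\Theta$ of their endpoints maps the tubes into the closed $e^{-m}\eps$-neighborhood of their cores.

Since $\eps$ is small, the images of the cubes under $u$ have diameters tending to $0$. Sort them according to a fixed finite cover of $M$ by balls. This writes $u\Theta u^{-1}$ as a product of a fixed number of endpoints of tame isotopies supported in balls, so it is short.

Now apply Lemma \ref{curves} to the images of the cores, which do not depend on $m$. For $m=o(n)$ large enough, the tame isotopy $u\Theta g_t\Theta^{-1}u^{-1}$ is conjugate, by an elementary diffeomorphism, to one supported in a ball. Its endpoint is therefore short, and so is $ug_1u^{-1}$.
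\end{proof}

In particular, all conjugates of $T$ by tame diffeomorphisms of $M$ are short. By (B) and Lemma \ref{swindle}, Proposition \ref{general} holds for isotopies supported in a fixed compact subset of $U_i$ when $j\leq2$. The general case follows by induction from the next lemma, whose proof occupies the rest of the section.

\begin{lem}\label{handle}
Suppose that $j\geq3$, and let $(h_t)$ be a tame isotopy supported in a fixed compact set $K\subset U_i$. Up to multiplication on both sides by short diffeomorphisms, $h_1$ is the endpoint of a tame isotopy supported in a fixed compact subset of $U_{i-1}$.
\end{lem}

The plan is to reproduce the motion of $\Sigma:=\Sigma_i$ by a fixed number of isotopies along lines.

\vspace{0.3cm}

\noindent{\bf Immersing the track.} Rescale the coordinates so that $K\cap\Sigma\subset\{|x|<1\}$ and $K$ misses $\{1\leq|x|\leq4,\ |y|\leq1\}$. Reparametrize $(h_t)$ so that it extends smoothly as a constant for $t\leq0$ and for $t\geq1$. For $t\in[-1,2]$ and small $w\in\R^{j-1}$, define a helix in $\R^j$ and a tube around it by
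$$\gamma(t):=\tfrac1{10}(\cos\omega t-1,\ \sin\omega t,\ t,\ 0,\dots,0),$$
$$\hat\gamma(t,w):=\gamma(t)+(w_1\cos\omega t,\ w_1\sin\omega t,\ w_2,\dots,w_{j-1}).$$
For $|x|\leq4$, set
$$F(x,t,w):=h_t\big(x,\hat\gamma(t,w)\big).$$

Pull back by $Dh_t$ the partial derivatives of $F$ at $w=0$. Those with respect to $x$ and $w$ form an orthonormal basis of the hyperplane orthogonal to the vector $(-\sin\omega t,\cos\omega t,0,\dots,0)$ of $\R^j$. The one with respect to $t$ has component at least $\omega/10-L$ along this vector, where $L$ is tame and independent of $\omega$. Taking $\omega:=10(L+1)$ makes $F$ a tame local diffeomorphism near $\{w=0\}$.

Let $\eta$ be a small scale, and restrict $F$ to $|w|\leq\eta$. Every tame map $G$ that is $\eta$-close to $F$ in $C^1$ is a tame local diffeomorphism. We claim that any two distinct points with $G(x,t,w)=G(x',t',w')$ satisfy
\begin{equation}\label{double}
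|t-t'|>\eta\qquad\mbox{and}\qquad|x|,|x'|<1.
\end{equation}
Indeed, $G$ is injective on sets whose diameter is at most a certain scale independent of $\eta$. If $|t-t'|\leq\eta$, then $|x-x'|$ is at most $\eta$ times a tame number independent of $\eta$, because $h_t^{-1}$ is tame. If $|x|\geq1$, then the images of both points under $F$ lie outside $K$. They thus equal $(x,\hat\gamma(t,w))$ and $(x',\hat\gamma(t',w'))$, which forces $|x-x'|+|t-t'|=O(\eta)$. In both cases the two points must coincide.

\vspace{0.3cm}

\noindent{\bf Excluding long chains of double points.} Let $x,x'$ have norm at most $2$. An {\em $\eps$-link} for $G$ from $x$ to $x'$ is a pair of points $P=(x,t,0)$ and $Q=(x',t',0)$ such that
$$t'\geq t+\eta\qquad\mbox{and}\qquad\mathrm{dist}(G(P),G(Q))\leq\eps.$$
An {\em $\eps$-chain} of length $\ell$ consists of points $x_0,\dots,x_\ell$ and $\eps$-links $(P_a,Q_a)$ from $x_{a-1}$ to $x_a$. It is {\em closed} if $x_\ell=x_0$.

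\begin{lem}\label{chains}
Within any prescribed scale of $F$ in $C^1$, there is a tame map $G$, equal to $F$ for $|x|\geq3$, that has no $\eps$-chain of length $k+1$ for some scale $\eps$.
\end{lem}

\begin{proof}
We perturb $k+2$ times. For $m=1,\dots,k+1$, the $m$-th perturbation removes the closed chains of length $\ell=m$. For $m=k+2$, it removes all chains of length $\ell=k+1$.

Suppose that $G$ has no closed $\eps$-chain of positive length less than $m$. Let $\delta\leq\eta$ be a scale with $\delta\,\Lip(G)\leq\eps/4$. Consider an $\eps'$-chain for a map $G'$, where $\eps'\leq\eps/4$ and $G'$ is $\eps/4$-close to $G$. Then $|x_a-x_b|\geq\delta$ whenever $0<b-a<m$. Otherwise, replacing $x_b$ by $x_a$ would give a closed $\eps$-chain of length $b-a$ for $G$. In particular, the closed chains removed earlier do not reappear.

Let $t_a$ and $t_a'$ be the times of the $a$-th link. For a closed chain, the cyclic sum of the numbers $t'_a-t_{a+1}$ is at least $\ell\eta$. So, after a cyclic relabeling, $t'_\ell-t_1\geq\eta$. It follows that the chains to be removed satisfy
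\begin{equation}\label{triang}
\mathrm{dist}\big(Q_a,\{P_1,\dots,P_a,Q_1,\dots,Q_{a-1}\}\big)\geq\delta\qquad(1\leq a\leq\ell).
\end{equation}

Embed $M$ in a Euclidean space, and let $\pi$ be the nearest point projection. Take a tame family of functions $\psi_c(x,t)\in[0,1]$ whose supports have bounded overlap, have diameter less than $\delta$, and lie in $\{|x|<3\}$. We require that at each point with $|x|\leq2$ some $\psi_c$ equals $1$. Let
$$G':=\pi\circ\Big(G+\sum_c\psi_c\,\xi_c\Big),$$
where the $\xi_c$ are independent random vectors, uniformly distributed in the ball whose radius is a small scale $\lambda$. All maps $G'$ are uniformly tame and as $C^1$-close to $G$ as required.

Fix points $P_a,Q_a$ that satisfy (\ref{triang}), and choose $c_a$ with $\psi_{c_a}(Q_a)=1$. The vector $\xi_{c_a}$ has no effect on the images of $P_1,\dots,P_a,Q_1,\dots,Q_{a-1}$. Condition on all other vectors, and reveal $\xi_{c_1},\dots,\xi_{c_\ell}$ in this order. At each step, the conditional probability that $\mathrm{dist}(G'(P_a),G'(Q_a))\leq\rho$ is $O((\rho/\lambda)^d)$. Hence all these inequalities hold with probability $O((\rho/\lambda)^{\ell d})$.

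The configurations $(x_a,t_a,t_a')$ that satisfy (\ref{triang}) form a bounded subset of $\R^s$. Here $s=\ell(k+2)$ for closed chains, and $s=\ell(k+2)+k$ in the last step. Since $d\geq k+3$, in both cases $\ell d-s\geq1$. Choose an $\eps'$-dense set of $O((\eps')^{-s})$ such configurations. If $G'$ has an $\eps'$-chain of the forbidden type, then one of them satisfies the above inequalities with $\rho=L'\eps'$, where $L'$ is tame and independent of $\eps'$. The probability of this is $O(\eps'(L'/\lambda)^{\ell d})$, which is less than $1$ for a small scale $\eps'$. We continue with a pair $(G',\eps')$ that has no such chain.
\end{proof}

We apply this lemma with a small scale, so that (\ref{double}) holds for $G$. Let $\rho\leq\eta$ be a scale with $4\rho\,\Lip(G)\leq\eps$, and restrict $G$ to $|w|\leq\rho$. Write $x\prec x'$ if $G(x,t,w)=G(x',t',w')$ for some $w,w'$ and some $t<t'$. In this case there is an $\eps$-link to $x'$ from every point within $\rho$ of $x$.

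Let $Z_0:=\R^k$, and let $Z_{l+1}$ be the set of $x'$ such that $x\prec x'$ for some $x$ at distance less than $\rho$ from $Z_l$. For $l\geq1$, every point of $Z_l$ ends an $\eps$-chain of length $l$. Hence $Z_{k+1}$ is empty. Take tame functions $b_l:\R^k\to[0,1]$ that equal $1$ on $Z_l$ and vanish outside its open $\rho$-neighborhood; thus $b_0=1$ and $b_{k+1}=0$. If $x\prec x'$, then $b_{l+1}(x')\geq b_l(x)$ for all $l$. Summing over $l$, we see that the tame function $\beta:=b_1+\dots+b_k$ satisfies
\begin{equation}\label{order}
0\leq\beta\leq k,\qquad\quad x\prec x'\ \Longrightarrow\ \beta(x')\geq\beta(x)+1.
\end{equation}

\vspace{0.1cm}

\noindent{\bf Moving along the track.} We now move the points of $\Sigma$ along their trajectories, in the order given by $\beta$. Fix a function $\chi:\R^k\to[0,1]$ that equals $1$ for $|x|\leq1$ and $0$ for $|x|\geq2$. Fix also $\theta:\R\to[0,1]$ that equals $0$ on $]-\infty,0]$ and $1$ on $[1/3,\infty[$. For $0\leq l\leq3k+1$, put
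$$s_l(x):=\chi(x)\,\theta\big(l/3-\beta(x)\big).$$
Then $s_0=0$ and $s_{3k+1}=\chi$. Moreover, $s_l=s_{l-1}$ outside
$$\Omega_l:=\{|x|\leq2,\ (l-2)/3\leq\beta(x)\leq l/3\}.$$

Let $(\psi_\tau)_{\tau\in[0,1]}$ be a tame isotopy of $\R$ such that $\psi_\tau(0)=\tau$ and $\psi_\tau$ is supported in $[-\eta,\tau+\eta]$. To get one, take the piecewise affine map that is the identity outside $[-\eta/2,\tau+\eta/2]$ and the translation by $\tau$ on $[-\eta/4,\eta/4]$, and convolve it with an even kernel of width $\eta/8$. Let $\zeta(w)\in[0,1]$ be tame and supported in $|w|\leq\rho/2$, with $\zeta(0)=1$. The formula
$$\Psi^l_\tau(x,t,w):=\big(x,\ t+s_l(x)\,\zeta(w)\,(\psi_\tau(t)-t),\ w\big)$$
defines a tame isotopy that preserves the lines in the $t$-direction. The map $\Psi^l_\tau(\Psi^{l-1}_\tau)^{-1}$ is supported in $\Omega_l\times[-\eta,\tau+\eta]\times\{|w|\leq\rho/2\}$. On a scale neighborhood of $\Omega_l$, the function $\beta$ varies by less than $1$. By (\ref{double}) and (\ref{order}), $G$ is injective over this neighborhood. We may therefore transport $\Psi^l_\tau(\Psi^{l-1}_\tau)^{-1}$ by $G$ to a tame isotopy $a^l_\tau$ of $M$. Its endpoint is short by Lemma \ref{lines}.

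We claim that, for all $|x|\leq4$,
\begin{equation}\label{move}
a^l_\tau\big(G(x,\tau s_{l-1}(x),0)\big)=G(x,\tau s_l(x),0).
\end{equation}
For $x\in\Omega_l$, this holds by construction. For $x\notin\Omega_l$, let $t:=\tau s_{l-1}(x)=\tau s_l(x)$. It suffices to show that $G(x,t,0)$ is not of the form $G(x',t',w')$ with $x'\in\Omega_l$ and $-\eta\leq t'\leq\tau+\eta$. Suppose that it is. By (\ref{double}), we have $\chi(x)=1$ and $|t-t'|>\eta$. If $t<t'$, then (\ref{order}) gives $\beta(x)\leq(l-3)/3$, so $t=\tau$ and $t'>\tau+\eta$. If $t>t'$, then $\beta(x)\geq(l+1)/3$, so $t=0$ and $t'<-\eta$. Both are impossible, and (\ref{move}) follows.

Let $a_\tau:=a_\tau^{3k+1}\cdots a^1_\tau$. It is supported within distance $o(1)$ of $K\cup\{|x|\leq2,|y|\leq1\}$, hence in a fixed compact subset of $U_i$ that misses $\Sigma\cap\{|x|\geq3\}$. Define $u_\tau:\R^k\to M$ by $u_\tau(x):=G(x,\tau\chi(x),0)$ for $|x|\leq4$ and by $u_\tau(x):=(x,0)$ for $|x|\geq3$. We have shown that $a_1$ is short and that
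$$a_\tau\circ u_0=u_\tau.$$

Next we remove the helix and the perturbation. Fix a compactly supported function $\zeta_0$ on $\R^j$, with values in $[0,1]$, that is radial, $1$-Lipschitz and equal to $1$ near $0$. Then
$$V_\tau(x,y):=\big(x,\ y+\zeta_0(y)\,\gamma(\tau\chi(x))\big)$$
is a tame isotopy supported in a ball. Write $V_\tau^{-1}h_\tau^{-1}u_\tau(x)=(x,0)+v_\tau(x)$. The map $v_\tau$ is tame, vanishes for $|x|\geq3$, and would vanish identically if $G$ were equal to $F$. Since $G$ was chosen within a small scale of $F$, the map $v_\tau$ tends to $0$ in $C^1$. Hence
$$c_\tau(x,y):=V_\tau\big((x,y)+\zeta_0(y)\,v_\tau(x)\big)$$
is a tame path of diffeomorphisms, and $h_\tau c_\tau(x,0)=u_\tau(x)$. Both $c_0$ and $c_1$ are endpoints of tame isotopies supported in a ball, so they are short. The tame isotopy $c_0^{-1}a_\tau^{-1}h_\tau c_\tau$ fixes $\Sigma$ pointwise and is supported in a fixed compact subset of $U_i$. In proving Lemma \ref{handle}, we may thus assume that $h_\tau$ itself fixes $\Sigma$ pointwise.

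\vspace{0.3cm}

\noindent{\bf Correcting the normal directions.} Let $A_\tau(x)$ be the derivative at $(x,0)$ of the $y$-component of $h_\tau$ with respect to $y$. It is the identity for $\tau=0$ and for $x$ outside a fixed ball. Take its polar decomposition $A_\tau=O_\tau\exp(B_\tau)$, with $O_\tau$ orthogonal and $B_\tau$ symmetric. Both $O$ and $B$ are tame, and $\|B\|_\infty=o(n)$. Consider the maps
$$(x,y)\mapsto\big(x,\ O_{\tau\zeta_0(y)}(x)\,y\big),$$
which preserve $|y|$, and the time-one maps of the vector fields $\zeta_0(y)\,B_\tau(x)\,y$ in the variable $y$. As $\tau$ varies, they form two tame isotopies that are supported in a ball and fix $\Sigma$ pointwise. Composing $h_\tau$ with their inverses, we may assume that $A_\tau$ is the identity.

We conclude as in Lemma \ref{arcs}. Let $\Delta(x,y):=(x,\lambda y)$ for a small scale $\lambda$, and let $R$ be large and fixed. On $\{|x|\leq R,\ |y|\leq2\}$, the difference $\Delta^{-1}h_\tau\Delta-Id$ tends to $0$ with all its derivatives in $(\tau,x,y)$, and it vanishes near $|x|=R$. Cut it off in $y$ and conjugate back by $\Delta$. This gives a tame isotopy $\tilde h_\tau$, supported in a ball, that equals $h_\tau$ on $\{|x|\leq R,\ |y|\leq\lambda\}$. The support of $\tilde h_\tau^{-1}h_\tau$ lies in a fixed compact subset of $U_i$ and misses a scale neighborhood of $\Sigma$. By Lemma \ref{push}, an elementary conjugacy moves it into a fixed compact subset of $U_{i-1}$.

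This proves Lemma \ref{handle}, hence Proposition \ref{general} and the Theorem. $\hfill\square$

\section{Appendix: no such criterion on $S^1$, on $S^2$ or on tori}

The following known examples show that some hypotheses on the dimension and on the fundamental group are necessary.

\vspace{0.3cm}

\noindent{\bf The circle.} The interval diffeomorphisms of \cite{Na,DE} are infinitely tangent to the identity at the endpoints, so they define smooth circle diffeomorphisms. Being $C^1$-distorted, they satisfy (\ref{sub}). However, the total variation of $\log Df^n$ grows linearly. This quantity is subadditive under composition, so they are undistorted in $\Diff^2(S^1)$.

\vspace{0.3cm}

\noindent{\bf The $2$-sphere.} Let $f$ rotate the parallel of height $z$ by an angle $\varphi(z)$, where $\varphi$ is nonconstant and vanishes near the poles. Then $\|Df^n\|_\infty=O(|n|)$. Franks and Handel \cite{FH} proved that if a distorted element of $\Diff^1_0(S^2)$ has at least three fixed points, then all its invariant probability measures are supported on its fixed point set. Hence $f$ is undistorted in this group.

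\vspace{0.3cm}

\noindent{\bf Tori.} For $d\geq2$, the diffeomorphism $f(z)=(z_1+\sin(2\pi z_2),z_2,\dots,z_d)$ of $\R^d/\Z^d$ also satisfies $\|Df^n\|_\infty=O(|n|)$. For a homeomorphism $g$ isotopic to the identity, with lift $\tilde g$, the diameter of $(\tilde g-Id)(\R^d)$ is subadditive under composition. It grows linearly along the powers of $f$, so $f$ is undistorted in $\Diff_0^\infty(\R^d/\Z^d)$.

\begin{small}
\begin{thebibliography}{99}

\bibitem{AL} {\sc E. Anders\'en \& L. Lempert.} On the group of holomorphic automorphisms of $\mathbb C^n$. {\em Invent. Math.} {\bf 110} (1992).

\bibitem{Av} {\sc A. Avila.} Distortion elements in $\Diff^\infty(\R/\Z)$. arXiv:0808.2334.

\bibitem{BIP} {\sc D. Burago, S. Ivanov \& L. Polterovich.} Conjugation-invariant norms on groups of geometric origin. {\em Adv. Stud. Pure Math.} {\bf 52} (2008).

\bibitem{CF} {\sc D. Calegari \& M. Freedman.} Distortion in transformation groups (with an appendix by Y. de Cornulier). {\em Geom. Topol.} {\bf 10} (2006), 267--293.

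\bibitem{DE} {\sc L. Dinamarca \& M. Escayola.} Some examples of distorted interval diffeomorphisms of intermediate regularity. arXiv:2012.00181.

\bibitem{EM} {\sc H. Eynard-Bontemps \& E. Militon.} Almost reducibility, distortion and local perfection for diffeomorphisms of one-manifolds. arXiv:2507.13770.

\bibitem{EN} {\sc H. Eynard-Bontemps \& A. Navas.} How (not) to prove (un)distortion for diffeomorphisms of one-manifolds. arXiv:2607.04001.

\bibitem{FH} {\sc J. Franks \& M. Handel.} Distortion elements in group actions on surfaces. {\em Duke Math. J.} {\bf 131} (2006), 441--468.

\bibitem{Gr} {\sc M. Gromov.} {\em Asymptotic invariants of infinite groups.} London Math. Soc. Lecture Note Ser. {\bf 182} (1993).

\bibitem{HRT} {\sc S. Haller, T. Rybicki \& J. Teichmann.} Smooth perfectness for the group of diffeomorphisms. {\em J. Geom. Mech.} {\bf 5} (2013). arXiv:math/0409605.

\bibitem{JM} {\sc R. Jerrard \& C. Maor.} Vanishing geodesic distance for right-invariant Sobolev metrics on diffeomorphism groups. {\em Ann. Global Anal. Geom.} {\bf 55} (2019).

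\bibitem{Ka} {\sc S. Kaliman.} Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$. {\em Proc. Amer. Math. Soc.} {\bf 113} (1991).

\bibitem{Mi} {\sc E. Militon.} \'El\'ements de distorsion de $\Diff_0^\infty(M)$. {\em Bull. Soc. Math. France} {\bf 141} (2013). The numbering used here is that of arXiv:1005.1765.

\bibitem{Na} {\sc A. Navas.} (Un)distorted diffeomorphisms in different regularities. {\em Israel J. Math.} {\bf 244} (2021). arXiv:2004.07055.

\bibitem{Sc} {\sc S. Schreiber.} On growth rates of subadditive functions for semiflows. {\em J. Differential Equations} {\bf 148} (1998).

\bibitem{Th} {\sc W. Thurston.} Foliations and groups of diffeomorphisms. {\em Bull. Amer. Math. Soc.} {\bf 80} (1974).

\bibitem{Ts} {\sc T. Tsuboi.} On the uniform perfectness of diffeomorphism groups. {\em Adv. Stud. Pure Math.} {\bf 52} (2008).

\bibitem{Ze} {\sc E. C. Zeeman.} Unknotting combinatorial balls. {\em Ann. of Math.} {\bf 78} (1963).

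\end{thebibliography}
\end{small}

\end{document}
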